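\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\ecl}{\overline{\mathrm{cl}}}
\newcommand{\Tr}{\mathcal{T}r}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}

\title{The Commutator Length of a Random Word}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
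Magee and Puder bounded the expected trace of a word in Haar-random unitary matrices in terms of its commutator length, and asked how this length is distributed for a long random word. We show that a random word of length $n$ in the commutator subgroup of the free group $\F_r$ has commutator length $\left(\frac14\log(2r-1)+o(1)\right)n/\log n$. This is asymptotically $3/2$ times its stable commutator length.

The result is a case of a general law. In any group, a symmetric finitely supported random walk of entropy $h$, conditioned to end in the commutator subgroup, has commutator length at most $(h/4+o(1))\,n/\log n$ after $n$ steps. Equality holds in every acylindrically hyperbolic group, and so in non-elementary hyperbolic groups, mapping class groups and $\mathrm{Out}(\F_r)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a group. The \emph{commutator length} $\cl(w)$ of $w\in[G,G]$ is the least $g$ for which $w=[u_1,v_1]\cdots[u_g,v_g]$ has a solution in $G$. Equivalently, it is the least genus of an orientable surface bounded by $w$. The \emph{stable commutator length} is $\scl(w)=\lim_m\cl(w^m)/m$.

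In the free group $\F_r$, $r\ge2$, both numbers govern matrix integrals. Substituting independent Haar-random elements of $\mathcal U(N)$ for the letters of $w$ gives a measure on $\mathcal U(N)$. Let $\Tr_w(N)$ be the mean of the trace under this measure. Magee and Puder \cite{MP} expand it as a sum over surfaces bounded by $w$, and deduce \cite[Corollary 1.8]{MP} that
\begin{equation}\label{eq:MP}
\Tr_w(N)=O_w\big(N^{1-2\cl(w)}\big)\qquad(N\to\infty).
\end{equation}
They also prove that these measures determine $\scl(w)$ \cite[Corollary 1.11]{MP}, and leave open whether they determine $\cl(w)$. In \cite[Section 6, Question 5]{MP} they ask for the distribution of $\cl(w)$ when $w$ is a long random word. We find its asymptotics, and we solve the same problem for random walks on a large class of groups.

\subsubsection*{Random words}

For even $n$, let $\W_n$ be the set of reduced words of length $n$ in $[\F_r,\F_r]$.

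\begin{thm}\label{thm:free}
For every $\varepsilon>0$ there is $c>0$ such that, for all large even $n$, all but a fraction $\exp(-cn/\log^2n)$ of the words $w\in\W_n$ satisfy
\[
\left|\cl(w)\cdot\frac{\log n}{n}-\frac{\log(2r-1)}{4}\right|\le\varepsilon .
\]
\end{thm}

Calegari and Walker \cite{CW} proved that $\scl(w)\log n/n\to\frac16\log(2r-1)$ in probability. So stabilization saves a third of the genus of a typical word.

\begin{cor}\label{cor:ratio}
Let $w$ be uniformly random in $\W_n$, and let $n\to\infty$.
\begin{enumerate}
\item $\cl(w)/\scl(w)\to3/2$ in probability. In particular, the measures that a typical word induces on the unitary groups determine its commutator length up to a factor $1+o(1)$.
\item For every $\varepsilon>0$, with probability tending to one, the rational function $\Tr_w(N)$ vanishes at $N=\infty$ to order at least $\left(\frac12\log(2r-1)-\varepsilon\right)n/\log n$.
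\end{enumerate}
\end{cor}

We also determine the whole lower tail of the distribution on the exponential scale.

\begin{thm}\label{thm:count}
Put $\omega=\log(2r-1)$. For every $\theta>0$, as $n\to\infty$ through even integers,
\[
\frac1n\log\#\left\{w\in\W_n\ \middle|\ \cl(w)\le\frac{\theta n}{\log n}\right\}\longrightarrow\min\left\{\frac\omega2+2\theta,\ \omega\right\}.
\]
\end{thm}

\subsubsection*{Main result}

Throughout the paper $\mu$ is a symmetric probability measure on a group $G$, whose support $S$ is finite and generates $G$. Let $s_1,s_2,\ldots$ be independent \emph{steps} with law $\mu$, and let $w_n=s_1\cdots s_n$. The \emph{entropy} of the walk is $h=\lim_nH(w_n)/n$, where $H$ is Shannon entropy.

An isometric action of $G$ on a metric space is \emph{acylindrical} if for every $D$ there are $R$ and $N_0$ such that, whenever $d(x,y)\ge R$, at most $N_0$ elements move both $x$ and $y$ by at most $D$. The group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov hyperbolic space \cite{Osin}.

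\begin{thm}[Main Theorem]\label{thm:main}
For every $\varepsilon>0$ there is $c>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item For arbitrary $G$,
\[
\PP\left(w_n\in[G,G]\ \text{ and }\ \cl(w_n)>\Big(\frac h4+\varepsilon\Big)\frac n{\log n}\right)\le e^{-cn/\log^2n}.
\]
\item If $G$ is acylindrically hyperbolic, then also
\[
\PP\left(w_n\in[G,G]\ \text{ and }\ \cl(w_n)<\Big(\frac h4-\varepsilon\Big)\frac n{\log n}\right)\le e^{-cn/\log^2n}.
\]
\end{enumerate}
\end{thm}

For even $n$, the probability that $w_n\in[G,G]$ is a return probability of a symmetric walk on a finitely generated abelian group, so it decays at most polynomially. Both bounds therefore survive conditioning on this event.

\subsubsection*{Where the constant comes from}

Here is an informal account of the proof. A surface of genus $g$ bounded by $w_n$ matches one half of the walk with the other half, and so saves $hn/2$ units of information. When $g$ has order $n/\log n$, there are only $n^{(2+o(1))g}$ such matchings. This forces $2g\log n\ge(h/2-o(1))n$.

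To attain the bound, we cut the walk into blocks of length about $\log n/(3h)$ and pair inverse blocks so that almost all vertices of the resulting surface are trivalent. Inverse blocks are plentiful. The difficulty is that each block can be used only once, while each pair of blocks must close up a trivalent vertex at both of its ends. We arrange the blocks in layers, in such a way that every free choice, among $n^{1-o(1)}$ options, is subject to three equalities between blocks and closes two vertices. These are exactly the proportions that the count allows, and a greedy procedure then succeeds.

\subsubsection*{Examples}
\begin{itemize}
\item Theorem \ref{thm:main} gives the exact constant for non-elementary hyperbolic groups, such as fundamental groups of closed hyperbolic manifolds, and for $\mathrm{Out}(\F_r)$. See \cite{Osin} for further acylindrically hyperbolic groups.
\item The mapping class group of a closed orientable surface of genus at least $3$ is perfect and acylindrically hyperbolic. By the Borel--Cantelli lemma, $\cl(w_n)\log n/n\to h/4$ almost surely. Here $\cl(w_n)$ is the least genus of the base of a surface bundle whose boundary is the mapping torus of $w_n$.
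\item Part (2) needs some hypothesis on $G$. Commutator length is bounded on $\mathrm{SL}_3(\Z)$ by bounded generation \cite{CK}, although $h>0$.
\end{itemize}

\subsection{Related lines of work}

\paragraph{I. Stable commutator length of random elements.}
Calegari and Maher \cite{CM} showed that $\scl$ typically has order $n/\log n$ in hyperbolic groups and in groups acting on hyperbolic spaces. Their upper bound cancels inverse subwords of logarithmic length, and we use this idea in Section \ref{sec:complete} to dispose of leftover blocks. The closest result to ours is the theorem of Calegari and Walker quoted above. They also build almost trivalent surfaces, by gluing together all the tripods that occur in $w$. Their surfaces wrap many times around $w$, which is harmless for $\scl$ but gives no sharp bound on $\cl$.

\paragraph{II. Quadratic equations.}
The description of $\cl$ in free groups by pairings of letters is due to Goldstein and Turner \cite{GT} and Culler \cite{Cul}. Olshanskii \cite{Ol} developed surface diagrams over hyperbolic groups. The cut-and-paste move in Lemma \ref{lem:short} belongs to this tradition, and Lemma \ref{lem:polygon} is a variant of Olshanskii's lemma on thin polygons (see \cite{OOS}). Wicks forms were enumerated in \cite{BV}, and conjugacy classes of commutators in \cite{Park}.

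\paragraph{III. Computing commutator length.}
Computing $\cl$ in a free group is NP-hard \cite{Heu}; for algorithms see \cite{BFI,Wang}. Theorem \ref{thm:free} shows that for most inputs the answer is determined, to first order, by the length alone.

\paragraph{IV. Entropy of random walks.}
Our lower bound reconstructs increments of the walk from a small amount of side information, using acylindricity. This is in the spirit of the ``pin-down'' method of Chawla, Forghani, Frisch and Tiozzo \cite{CFFT} for identifying Poisson boundaries.

\subsection{Paper organization}

Section \ref{sec:pairings} collects facts about pairings and reduces Theorem \ref{thm:main} to two estimates on an expectation. The upper estimate is proved in Section \ref{sec:upper}. Section \ref{sec:geometry} shows that a surface of small genus matches a geodesic with itself, and Section \ref{sec:entropy} derives the lower estimate from this. The results on random words are deduced in Section \ref{sec:applications}, and Section \ref{sec:open} lists open problems.

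\begin{rem}
Question 5 of \cite{MP} also asks about the distribution of $\Tr_w(N)$ itself and about stabilizers in mapping class groups. On the former we prove only the one-sided bound of Corollary \ref{cor:ratio}, and on the latter nothing. Nor do we settle the first question of \cite{MP}, whether a word inducing Haar measure on every $\mathcal U(N)$ must be primitive.
\end{rem}

\section{Surfaces from pairings}\label{sec:pairings}

\subsection{Pairings and their genus}

A \emph{pairing} is a fixed-point-free involution $\alpha$ of $\{1,\ldots,2e\}$. Gluing side $i$ of a $2e$-gon to side $\alpha(i)$, reversing direction, gives a closed orientable surface. If the corners fall into $v$ classes, called \emph{vertices}, its genus is
\begin{equation}\label{eq:euler}
\mathrm{genus}(\alpha)=\tfrac12(1+e-v).
\end{equation}
The empty pairing has genus $0$. A \emph{paired word} is a sequence of \emph{letters} $y_1,\ldots,y_{2e}\in G$ together with a pairing such that $y_{\alpha(i)}=y_i^{-1}$. Its \emph{value} is $y_1\cdots y_{2e}$. Its \emph{formal word} is obtained by replacing each pair of letters with a new free generator and its inverse.

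\begin{fact}[\cite{GT,Cul}]\label{fact:culler}
Let $w$ be an element of the commutator subgroup of a free group, written as a sequence of basis elements and their inverses. Then $\cl(w)$ is the least genus of a pairing that makes this sequence a paired word.
\end{fact}

A formal word admits only one pairing. Hence the genus of a paired word equals the commutator length of its formal word, and it bounds the commutator length of its value.

\begin{lem}\label{lem:HZ}
At most $5^ee^{2g}$ pairings of $\{1,\ldots,2e\}$ have genus $g$.
\end{lem}

\begin{proof}
Call this number $\epsilon_g(e)$. The Harer--Zagier recursion \cite{HZ} reads
\[
(e+1)\epsilon_g(e)=2(2e-1)\epsilon_g(e-1)+(e-1)(2e-1)(2e-3)\epsilon_{g-1}(e-2).
\]
So $\epsilon_g(e)\le4\epsilon_g(e-1)+4e^2\epsilon_{g-1}(e-2)$, and the bound follows by induction on $e$.
\end{proof}

\begin{lem}\label{lem:sides}
Consider a non-empty paired word of genus $g$ in which no two consecutive letters are paired with each other. It is a concatenation $U_1\cdots U_k$ of $k\le12g$ subwords, and there is a pairing $\alpha$ of $\{1,\ldots,k\}$, of genus $g$, such that the letters of $U_t$ are paired, in reverse order, with those of $U_{\alpha(t)}$.
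\end{lem}

\begin{proof}
The boundary of the polygon becomes a graph in the surface. By assumption, only the vertex containing the initial corner can have valence one. Suppress all other vertices of valence two. The new graph has $e$ edges and $v=e+1-2g$ vertices, and $2e\ge3(v-1)+1$. Thus $e<6g$. Let the $U_t$ be the subwords read along the two sides of its edges.
\end{proof}

\subsection{Commutator length outside the commutator subgroup}

To avoid conditioning, we extend $\cl$ to all of $G$. Write the abelianization of $G$ as a direct sum of $p$ cyclic groups, and lift their generators to $t_1,\ldots,t_p\in G$. For $x\in G$ let $\sigma(x)=t_1^{n_1}\cdots t_p^{n_p}$ have the same image as $x$, with $0\le n_i<m_i$ if the $i$-th summand has finite order $m_i$. Put
\[
\ecl(x)=\cl\big(x\sigma(x)^{-1}\big).
\]
Then $\ecl=\cl$ on $[G,G]$. Since $\mu$ is symmetric, the expected $S$-length of $\sigma(w_n)$ is $O(\sqrt n)$.

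\begin{lem}\label{lem:lip}
There is $C_0$ such that $|\ecl(xsy)-\ecl(xy)|\le C_0$ for all $x,y\in G$ and $s\in S$.
\end{lem}

\begin{proof}
The function $\Delta(x,y)=\cl(xy^{-1})\in[0,\infty]$ is a bi-invariant metric. Exchanging two adjacent factors of a product moves it by at most $1$. One passes from $\sigma(x)\sigma(y)$ to $\sigma(xy)$ by at most $p$ exchanges, followed by deleting each $t_i^{m_i}$ at most once. So $\Delta(\sigma(x)\sigma(y),\sigma(xy))$ is bounded by a constant $C$. Therefore
\[
\ecl(xsy)\le1+\ecl(xys)\le1+\ecl(xy)+\ecl(s)+C .
\]
For the reverse inequality, insert $s^{-1}$.
\end{proof}

\subsubsection*{Reduction of the main theorem}

Changing one step changes $\ecl(w_n)$ by at most $2C_0$. McDiarmid's inequality \cite{McD} gives
\begin{equation}\label{eq:conc}
\PP\big(|\ecl(w_n)-\E\,\ecl(w_n)|\ge x\big)\le2\exp\left(-\frac{x^2}{2C_0^2n}\right).
\end{equation}
Taking $x=\varepsilon n/(2\log n)$ reduces Theorem \ref{thm:main} to the next two statements.

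\begin{thm}\label{thm:upper}
For arbitrary $G$ we have $\E\,\ecl(w_n)\le(h/4+o(1))\,n/\log n$.
\end{thm}

\begin{thm}\label{thm:lower}
If $G$ is acylindrically hyperbolic, then $\E\,\ecl(w_n)\ge(h/4-o(1))\,n/\log n$.
\end{thm}

Both proofs use the Shannon theorem for random walks \cite{Der,KV}:
\begin{equation}\label{eq:shannon}
\E\left|-\tfrac1n\log\mu^{*n}(w_n)-h\right|\longrightarrow0 .
\end{equation}

\section{A surface of small genus bounded by the walk}\label{sec:upper}

In this section we prove Theorem \ref{thm:upper}. Fix $\varepsilon>0$. Implied constants may depend on $\mu$ and $\varepsilon$.

\subsection{Blocks, layers and bands}

Fix a positive integer $d\ge\log|S|/(h+2\varepsilon)$. Let $\ell$ be the largest multiple of $d$ with $3(h+2\varepsilon)\ell\le\log n$. Put
\[
\nu=\mu^{*\ell},\qquad T=\big\{x\in G\ \big|\ \nu(x)\ge e^{-(h+\varepsilon)\ell}\big\}.
\]
Both $\nu$ and $T$ are invariant under inversion. By \eqref{eq:shannon} and the choice of $\ell$,
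\begin{equation}\label{eq:T}
\nu(T)=1-o(1),\qquad|T|^3\le n^{1-\varepsilon/(h+2\varepsilon)},\qquad|S|^{\ell/d}\le n^{1/3}.
\end{equation}
Let $q=\lfloor\log n\rfloor$, let $P$ be the largest multiple of $q$ with $6\ell q^2P\le n$, and let $K=q^2P$. Then $P=n^{1-o(1)}$ and $n-6\ell K=O(\log^4n)$.

Cut the first $6\ell K$ steps into \emph{blocks} of $\ell$ steps. The values of the blocks are independent with law $\nu$, and we use the same symbol for a block and its value. Group the blocks into $K$ consecutive \emph{units} of six. The blocks of unit $j$ are named, in order,
\[
A'_j\ \ B'_j\ \ C'_j\ \ A_j\ \ B_j\ \ C_j .
\]
For $1\le s\le q^2$, \emph{layer} $s$ consists of the $P$ units $j\equiv s\pmod{q^2}$. The layers are grouped into $q$ \emph{bands}, each made of $q$ consecutive layers.

We shall choose an ordering $j_1,\ldots,j_P$ of every layer, one band at a time. Given an ordering, write $j_t^+=j_{t+1}$, with indices modulo $P$. For $s\ge2$, the map
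\[
j\longmapsto j^+-1
\]
is a bijection from layer $s$ to layer $s-1$.

Suppose that all layers of a band have been ordered. Starting from each unit of its highest layer, apply this map $q-1$ times. This partitions the band into $P$ chains of length $q$. Concatenate the chains into $q$ \emph{lists} of length $P$, and assign one list to each layer of the next band. A list $i_1,\ldots,i_P$ satisfies
\begin{equation}\label{eq:list}
i_{t+1}+1=i_t^+\qquad\text{whenever }q\nmid t .
\end{equation}

\subsection{Ordering a layer}

Order the layers of the first band increasingly. Consider a layer in a later band, with list $i_1,\ldots,i_P$, and put $i_{P+1}=i_1$. Let $a_0$ be an auxiliary independent sample from $\nu$. For $t=1,\ldots,P$ in turn, form the \emph{request}
\[
z_t=\big(a_{t-1}^{-1},\ B_{i_t}^{-1},\ C_{i_{t+1}}^{-1}\big).
\]
\begin{itemize}
\item If $z_t\in T^3$ and some unused unit $j$ of the layer has $(A'_j,B'_j,C'_j)=z_t$, let $j_t$ be the first such unit and put $a_t=A_{j_t}$. We say that position $t$ is \emph{served}.
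\item Otherwise leave position $t$ empty, and let $a_t$ be a new auxiliary sample from $\nu$.
\end{itemize}
At the end, fill the empty positions with the unused units in increasing order.

Position $t$ is \emph{good} if $t\ge2$ and positions $t-1$ and $t$ are both served. All other positions, including those of the first band, are \emph{bad}. Let $b$ be the total number of bad positions in all layers.

\begin{lem}\label{lem:greedy}
$\E\,b=o(K)$.
\end{lem}

\begin{proof}
Fix a layer outside the first band. Its list was constructed without looking at the $B$- and $C$-blocks of the preceding band. So the pairs $(B_{i_t},C_{i_{t+1}})$ are independent with law $\nu^2$.

Condition on the list, on these pairs, and on all primed blocks of the layer. Each $a_t$ is either a new auxiliary sample or the $A$-block of a unit that was selected without looking at that block. So $a_0,a_1,\ldots$ are conditionally independent with law $\nu$. Since $\nu$ is symmetric, the requests are independent with law $\nu^3$.

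For $z\in T^3$, let $X_z$ count the requests equal to $z$, and let $X'_z$ count the units of the layer with $(A',B',C')=z$. Both are binomial with parameters $P$ and $\nu^3(z)$, so $\E|X_z-X'_z|\le2\sqrt{P\nu^3(z)}$. Exactly $\min(X_z,X'_z)$ requests equal to $z$ are served. By Cauchy--Schwarz and \eqref{eq:T}, the expected number of unserved positions is at most
\[
3P(1-\nu(T))+2\sqrt{P|T|^3}=o(P).
\]
Each unserved position spoils at most two positions. There are also $K/q$ positions in the first band and $q^2$ positions with $t=1$.
\end{proof}

\subsection{Counting vertices}

At every good position $t$ we form three pairs of mutually inverse blocks:
\begin{equation}\label{eq:pairs}
A_{j_{t-1}}\sim A'_{j_t},\qquad B_{i_t}\sim B'_{j_t},\qquad C_{i_{t+1}}\sim C'_{j_t}.
\end{equation}
Every unit appears once in its own ordering and at most once in a list, so no block is used twice. All paired blocks have values in $T$.

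Write $(X\,|\,Y)$ for the corner between consecutive blocks $X$ and $Y$. Call three corners $(X_1|Y_1)$, $(X_2|Y_2)$, $(X_3|Y_3)$ a \emph{triangle} if $Y_1\sim X_2$, $Y_2\sim X_3$ and $Y_3\sim X_1$. Gluing identifies the beginning of each block with the end of its partner. Hence a triangle is a complete vertex, however the rest of the polygon is glued.

\begin{lem}\label{lem:triangles}
The pairs \eqref{eq:pairs} create at least $2K-4b-K/q$ triangles.
\end{lem}

\begin{proof}
If positions $t$ and $t+1$ of a layer are good, then
\[
\big(C'_{j_t}\,\big|\,A_{j_t}\big),\qquad\big(A'_{j_{t+1}}\,\big|\,B'_{j_{t+1}}\big),\qquad\big(B_{i_{t+1}}\,\big|\,C_{i_{t+1}}\big)
\]
is a triangle. This gives at least $K-2b$ triangles.

Next suppose that position $t$ is good, that $q\nmid t$, and that the unit $i_t^+$ occupies a good position in its own layer. The last condition gives $A_{i_t}\sim A'_{i_t^+}$. By \eqref{eq:list}, the block $A'_{i_t^+}$ immediately follows $C_{i_{t+1}}$. So
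\[
\big(B'_{j_t}\,\big|\,C'_{j_t}\big),\qquad\big(C_{i_{t+1}}\,\big|\,A'_{i_t^+}\big),\qquad\big(A_{i_t}\,\big|\,B_{i_t}\big)
\]
is a triangle. Different positions, in the same layer or not, have different units $i_t^+$. This gives at least $K-2b-K/q$ further triangles.

The two families use corners of different kinds, and within a family the first corner determines the position. So all these triangles are distinct.
\end{proof}

\subsection{Completing the pairing}\label{sec:complete}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Cut every block whose value is not in $T$ into $d$ parts of $\ell/d$ steps, and leave the other blocks whole. Call the results \emph{pieces}. By \eqref{eq:T}, the expected number of pieces is $6K+o(K)$, and their values lie in a fixed symmetric set of size at most $2n^{1/3}$.

Let $N_x$ count the pieces of value $x$. Reversing a block and inverting its steps preserves its law and inverts the values of its pieces. So $N_x-N_{x^{-1}}$ is a sum of $6K$ independent centered variables, one for each block. For a single block, the squares of these variables, summed over $x$, total at most $4d^2$. By Cauchy--Schwarz,
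\[
\E\sum_x|N_x-N_{x^{-1}}|\le\big(2n^{1/3}\cdot24Kd^2\big)^{1/2}=O(n^{2/3}).
\]

Extend \eqref{eq:pairs} to a maximal collection of disjoint pairs of mutually inverse pieces. At most $\sum_x|N_x-N_{x^{-1}}|+2n^{1/3}$ pieces remain unpaired, where the second term accounts for values with $x=x^{-1}$. Delete these pieces and the last $n-6\ell K$ steps. By Lemma \ref{lem:lip}, this changes $\ecl$ by $O(n^{2/3}\log n)$ in expectation.

What remains is a paired word whose letters are pieces, and it contains all the triangles of Lemma \ref{lem:triangles}. In expectation it has at most $3K+o(K)$ pairs and, by Lemma \ref{lem:greedy}, at least $2K-o(K)$ vertices. By \eqref{eq:euler},
\[
\E\,\ecl(w_n)\le\frac K2+o(K)=(1+o(1))\frac n{12\ell}=\left(\frac{h+2\varepsilon}4+o(1)\right)\frac n{\log n}.
\]
Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Matching a geodesic with itself}\label{sec:geometry}

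In this section and the next, $G$ is acylindrically hyperbolic. By \cite[Theorem 1.2]{Osin}, it has a symmetric generating set $Y\not\ni1$, possibly infinite, whose Cayley graph $X$ is hyperbolic and carries a non-elementary acylindrical action. Adding finitely many generators changes the metric in a bi-Lipschitz way, so we may assume $S\subset Y\cup\{1\}$.

Write $d$ for the metric of $X$, put $|x|=d(1,x)$, and let $\langle x,y\rangle=\frac12(|x|+|y|-d(x,y))$. Fix $\delta\ge1$ with the following two properties. First, $\langle x,z\rangle\ge\min(\langle x,y\rangle,\langle y,z\rangle)-\delta$ for all $x,y,z$. Second, points of a geodesic triangle with the same image in its comparison tripod are at distance at most $\delta$. By a half-integer we mean an element of $\frac12\Z$.

\subsection{Broken geodesics}

Approximating a polygon with $k$ sides by a tree loses $O(\log k)$ on each side. Our sides have logarithmic length on average, so we need a total loss of $O(k)$.

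\begin{lem}\label{lem:polygon}
Let $\gamma\colon[0,L]\to X$ be a geodesic from $1$ to $w\in G$. Let $p$ be a path from $1$ to $w$ made of geodesic segments $p_1,\ldots,p_k$ with endpoints in $G$, each parametrized by arclength from $0$. There are a measure-preserving involution, defined almost everywhere on the disjoint union of the domains of $\gamma,p_1,\ldots,p_k$, and a subdivision of $[0,L]$ into consecutive, possibly degenerate, intervals $J_1,\ldots,J_k$ with half-integer endpoints, such that:
\begin{enumerate}
\item the involution matches $J_t$ with a subinterval of $p_t$, by an integer translation;
\item no point is matched with a point of the same segment;
\item outside a set of measure at most $6\delta k$, matched points are at distance at most $7\delta$ in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a=(\log2)/(2\delta)$. We use the chain inequality familiar from the construction of visual metrics \cite{GH}: for $m\ge1$,
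\begin{equation}\label{eq:chain}
e^{-a\langle y_0,y_m\rangle}\le2\sum_{i=1}^me^{-a\langle y_{i-1},y_i\rangle}.
\end{equation}
To prove it, call the sum $\Sigma$, and choose a term such that the terms before it and the terms after it each total at most $\Sigma/2$. This splits the chain into at most three parts. By induction, the endpoints $y,y'$ of each part satisfy $e^{-a\langle y,y'\rangle}\le\Sigma$. Applying hyperbolicity twice costs a factor $e^{2a\delta}=2$.

Let $p_t$ run from $x_{t-1}$ to $x_t$, and put $\beta_t=\langle x_{t-1},x_t\rangle$. Choose geodesics $\gamma_t$ from $1$ to $x_t$, with $\gamma_k=\gamma$. Define a continuous height $f\ge0$ on the domain of $p$: along $p_t$ it descends with slope $-1$ from $|x_{t-1}|$ to $\beta_t$, and then ascends with slope $1$ to $|x_t|$. By the tripod condition, the point of height $\rho$ on the descending part is within $\delta$ of $\gamma_{t-1}(\rho)$, and the one on the ascending part is within $\delta$ of $\gamma_t(\rho)$.

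Let $\rho>0$ not be a half-integer, and consider a component of $\{f>\rho\}$. It begins on the ascending part of some $p_s$. If it ends on the descending part of some $p_t$, then $t>s$, and we match its two endpoints. Otherwise it reaches the end of $p$. This happens for exactly one component when $\rho<L$, and never when $\rho>L$. In this case we match its first endpoint with the point $\rho$ of $\gamma$, and put $t=k+1$.

This involution preserves measure and satisfies (2). The point matched with $\rho\in[0,L]$ is the last point of $p$ at height $\rho$. It moves forward as $\rho$ increases, and it changes segment only when $\rho$ passes some $\beta_t$. This gives (1).

Give the component above the weight $\sum_{s<i<t}e^{-a(\beta_i-\rho)}$. If the weight is at most $1$, then $\langle x_s,x_{t-1}\rangle\ge\rho-2\delta$; this follows from \eqref{eq:chain} when $t-1>s$, and is trivial when $t-1=s$. Then $d(\gamma_s(\rho),\gamma_{t-1}(\rho))\le5\delta$, so the matched points are within $7\delta$.

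For fixed $\rho$, an index $i$ contributes to at most one component, and only if $\beta_i>\rho$. So the integral over $\rho$ of the number of components of weight greater than $1$ is at most
\[
\sum_{i=1}^k\int_0^{\beta_i}e^{-a(\beta_i-\rho)}\,d\rho\le\frac ka\le3\delta k .
\]
Each component accounts for two points, which proves (3).
\end{proof}

\subsection{Shortest paired words}

Let $w\in[G,G]$ with $\cl(w)\le g$. Writing out a product of commutators gives a paired word with letters in $Y$, value $w$ and genus at most $g$. Let $W$ be a shortest such word. It traces a path in $X$ from $1$ to $w$. No two consecutive letters of $W$ are paired, since deleting them would not change the genus. So Lemma \ref{lem:sides} gives $W=U_1\cdots U_k$ with $k\le12g$.

\begin{lem}\label{lem:short}
Write $W=P\,U\,Q\,U^{-1}R$, where $U=U_t$ and $U^{-1}=U_{\alpha(t)}$ have $u$ letters each. Then the part of the path traced by $Q$ is at distance at least $u$ from the parts traced by $P$ and $R$. In particular, $U$ and $U^{-1}$ trace geodesics.
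\end{lem}

\begin{proof}
An empty subword traces a single vertex, and in all cases it suffices to consider vertices. Write $P=P_1P_2$ and $Q=Q_1Q_2$, and let $Z$ be a geodesic word with the same value as $P_2UQ_1$. The word
\[
W'=P_1\,Z\,Q_2\,Q_1\,Z^{-1}P_2\,R
\]
has value $w$. Pair $Z$ with $Z^{-1}$, and pair the other letters as before. The formal word of $W'$ is a homomorphic image of that of $W$: send the first letter of $U$ to $P_2^{-1}ZQ_1^{-1}$, send its other letters to $1$, and fix the remaining generators. By Fact \ref{fact:culler}, $W'$ has genus at most $g$. By minimality, $Z$ has at least $u$ letters. This proves the claim for $P$. The claim for $R$ follows by applying the same argument to $W^{-1}$.
\end{proof}

\subsection{Schemes}

\begin{defn}
Let $g\ge1$. A \emph{$g$-scheme} on $[0,L]$ consists of a subdivision into consecutive, possibly degenerate, intervals $J_1,\ldots,J_k$ with half-integer endpoints, where $k\le12g$; a pairing $\alpha$ of $\{1,\ldots,k\}$ of genus at most $g$; and half-integers $c_t=c_{\alpha(t)}\in J_t+J_{\alpha(t)}$. Its \emph{reflection} is the partial map
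\[
\psi(\rho)=c_t-\rho,\qquad\text{defined when }\rho\in J_t\text{ and }c_t-\rho\in J_{\alpha(t)}.
\]
\end{defn}

Away from the half-integers, $\psi$ is a measure-preserving involution of its domain.

\begin{lem}\label{lem:schemes}
If $g=o(n)$, there are at most $\exp(2g\log n+o(n))$ $g$-schemes on intervals of length at most $2n$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:HZ}, there are at most $(6g)^{2g}e^{O(g)}$ choices for $k$ and $\alpha$. There are at most $\binom{4n+k}{k}$ choices for the endpoints. By the inequality of arithmetic and geometric means, there are at most $(1+8n/k)^{k/2}$ choices for the $c_t$. The last two bounds are $e^{o(n)}$, because $k=o(n)$.
\end{proof}

\begin{prop}\label{prop:scheme}
Let $1\ne w\in[G,G]$ have $\cl(w)\le g$, and let $\gamma\colon[0,L]\to X$ be a geodesic from $1$ to $w$. There are a $g$-scheme on $[0,L]$ and elements $v_1,\ldots,v_k\in G$ with the following property. For all $\rho\in[0,L]$ outside a set of measure at most $312\delta g$, the point $\psi(\rho)$ is defined and
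\[
d\big(v_t\gamma(\rho),\gamma(\psi(\rho))\big)\le14\delta,\qquad\text{where }\rho\in J_t .
\]
\end{prop}

\begin{proof}
Take $W=U_1\cdots U_k$ and $\alpha$ as above. Let $p_t$ be the geodesic traced by $U_t$, and apply Lemma \ref{lem:polygon}. Let $\hat J_t\subset p_t$ be the interval matched with $J_t$. Since $U_{\alpha(t)}=U_t^{-1}$, some $v_t\in G$ carries $p_t$ to the reverse of $p_{\alpha(t)}$.

Let $\rho\in J_t$ be matched with $x\in\hat J_t$, and put $x^*=v_tx\in p_{\alpha(t)}$. Discard $\rho$ if $x$ or $x^*$ lies in the exceptional set of Lemma \ref{lem:polygon}(3), or if $x$ is within $7\delta$ of an endpoint of $\hat J_t$. The discarded set has measure at most $12\delta k+14\delta k\le312\delta g$.

For any other $\rho$, let $y$ be the point matched with $x^*$, so that $d(x^*,y)\le7\delta$. We claim that $y$ belongs to $\gamma$. Let $\mathcal Q$ be the part of the path between $p_t$ and $p_{\alpha(t)}$, and let $\mathcal P$ be the union of the parts before and after them. Let $u$ be the length of $p_t$. By Lemma \ref{lem:short}, a point of $p_t$ or $p_{\alpha(t)}$ at arclength $s$ from the end of that segment adjacent to $\mathcal P$ is at distance exactly $s$ from $\mathcal P$ and $u-s$ from $\mathcal Q$. The points $x$ and $x^*$ have the same $s$, and $7\delta<s<u-7\delta$.

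It follows that $y\notin\mathcal P\cup\mathcal Q$. By Lemma \ref{lem:polygon}(2), $y$ is not on $p_{\alpha(t)}$. If $y$ were on $p_t$, comparing distances to $\mathcal P$ would show that $y$ is within $7\delta$ of $x$ along $p_t$. Then $y\in\hat J_t$, so $y$ would be matched with a point of $\gamma$ and not with $x^*$. This proves the claim.

Thus $y=\gamma(\rho')$ with $\rho'\in J_{\alpha(t)}$, and $d(v_t\gamma(\rho),\gamma(\rho'))\le14\delta$. By Lemma \ref{lem:polygon}(1), the sum $\rho+\rho'$ is an integer that depends only on the pair $\{t,\alpha(t)\}$. Call it $c_t$. If all of $J_t$ and $J_{\alpha(t)}$ was discarded, choose any admissible value for $c_t$.
\end{proof}

\section{The entropy cost of a surface}\label{sec:entropy}

In this section we prove Theorem \ref{thm:lower}. We attach to the walk a record of entropy about $2g\log n$. Given the record, almost every long increment can be recovered either from the past or from the future.

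\subsection{An entropy inequality}

\begin{lem}\label{lem:entropy}
Let $\xi_1,\xi_2,\ldots$ be finitely many independent, finitely valued random variables, and let $V_j$ be a function of $\xi_j$ with law $\nu$. Let $\D$ be a function of all the $\xi_j$, and let $E_j$ be events determined by $\D$. Suppose that on $E_j$ the variable $V_j$ is a function of $\D$ and $\xi_{<j}=(\xi_1,\ldots,\xi_{j-1})$. Then
\[
H(\D)\ge\sum_j\E\big[-\mathbf 1_{E_j}\log\nu(V_j)\big].
\]
\end{lem}

\begin{proof}
By the chain rule for mutual information and by independence,
\[
H(\D)=\sum_jI(\D;\xi_j\mid\xi_{<j})\ge\sum_jI(\D;V_j\mid\xi_{<j})=\sum_j\big(H(V_j)-H(V_j\mid\D,\xi_{<j})\big).
\]
On $E_j$, the conditional law of $V_j$ given $(\D,\xi_{<j})$ has entropy zero. Off $E_j$, Gibbs' inequality bounds its entropy by the conditional mean of $-\log\nu(V_j)$. Finally $H(V_j)=\E[-\log\nu(V_j)]$.
\end{proof}

\subsection{Anchored blocks}

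By Kingman's theorem, $|w_n|/n$ converges in $L^1$ to $\lambda=\inf_n\E|w_n|/n$. The action is non-elementary, so $\lambda>0$ by \cite[Theorem 1.2]{MT}.

We use two integer constants $\ell$ and $q$, unrelated to those of Section \ref{sec:upper}. We shall choose $\ell$ large, then $q$ large, and then let $n\to\infty$. By Lemma \ref{lem:lip} we may assume that $\ell q$ divides $n$. Put
\[
m=n/\ell,\qquad z_i=w_{i\ell},\qquad b_i=z_{i-1}^{-1}z_i\quad(1\le i\le m).
\]
\emph{Block} $i$ consists of the $\ell$ steps whose product is $b_i$. Let
\[
g=\big\lceil\E\,\ecl(w_n)+n^{2/3}\big\rceil ,
\]
so $g=o(n)$ by Theorem \ref{thm:upper}. Put $w=w_n\sigma(w_n)^{-1}$, and let $\Omega$ be the event that $w\ne1$, $\cl(w)\le g$ and $|\sigma(w_n)|\le n^{2/3}$. By \eqref{eq:conc}, Markov's inequality and $\lambda>0$, we have $\PP(\Omega)\to1$. All choices below are made as functions of the steps.

Fix a geodesic $[1,x]$ for every $x\in G$. On $\Omega$, let $\gamma=[1,w]$, of length $L\le2n$, and take the scheme $(J_t,\alpha,c_t)$ and the elements $v_t$ of Proposition \ref{prop:scheme}. Apply Lemma \ref{lem:polygon} to $\gamma$ and to the path made of the $m$ segments $z_{i-1}[1,b_i]$ followed by a geodesic from $w_n$ to $w$. This gives a second subdivision $I_1,\ldots,I_{m+1}$ of $[0,L]$, with $|I_i|\le|b_i|\le\ell$ for $i\le m$ and $|I_{m+1}|\le n^{2/3}$.

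Let $D=28\delta+1$. Let $R$ be given by acylindricity for the displacement $2D$, and put $R'=R+14\delta+1$. Call $\rho\in[0,L]$ \emph{exceptional} if it is a half-integer, if it is excluded in Proposition \ref{prop:scheme}, or if one of the points $\rho$ and $\psi(\rho)$
\begin{itemize}
\item lies in $I_{m+1}$, or
\item lies in the exceptional set of Lemma \ref{lem:polygon}(3) for the path just described, or
\item is within $R'$ of an endpoint of some $I_i$ or $J_t$.
\end{itemize}
Call $\rho$ \emph{regular} if neither $\rho$ nor $\rho+R'$ is exceptional. Since $\psi$ preserves measure and $g\ge n^{2/3}$, the points that are not regular have measure at most $C_1(g+m)$, where $C_1$ depends only on $\delta$ and $R$.

Block $i$ is \emph{anchored} if $I_i$ contains a regular point. In that case choose one, $\rho_i$, and define $t(i)$ and $i'\le m$ by $\rho_i\in J_{t(i)}$ and $\psi(\rho_i)\in I_{i'}$. Off $\Omega$, no block is anchored. Let $u$ be the number of blocks that are not anchored.

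\begin{lem}\label{lem:anchored}
For every $\varepsilon>0$ and every sufficiently large $\ell$, we have $\ell\,\E u\le\varepsilon n$ for all large $n$.
\end{lem}

\begin{proof}
On $\Omega$, the intervals $I_i$ of the unanchored blocks have total length at most $C_1(g+m)$. Also $\sum_{i\le m}|I_i|\ge|w_n|-2n^{2/3}$, and each difference $|b_i|-|I_i|$ is non-negative. Hence, on $\Omega$,
\[
\lambda\ell u\le\sum_{i\le m}\big||b_i|-\lambda\ell\big|+\Big(\sum_{i\le m}|b_i|-|w_n|\Big)+2n^{2/3}+C_1(g+m).
\]
The right side is non-negative off $\Omega$ too. Taking expectations and using $\E|w_n|\ge\lambda n$, we get
\[
\frac{\ell\,\E u}{n}\le\frac{2\,\E\big||w_\ell|-\lambda\ell\big|+C_1}{\lambda\ell}+o(1)\qquad(n\to\infty).
\]
The first term on the right tends to $0$ as $\ell\to\infty$.
\end{proof}

The next lemma is the only place where acylindricity is used.

\begin{lem}\label{lem:finite}
There is a finite set $\Phi\subset G$, depending on $\ell$ but not on $q$ or $n$, such that every anchored block satisfies
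\[
\varphi_i:=z_{i'-1}^{-1}\,v_{t(i)}\,z_{i-1}\in\Phi .
\]
\end{lem}

\begin{proof}
The points $\rho_i$ and $\rho_i+R'$ lie in $I_i\cap J_{t(i)}$, and their reflections lie in $I_{i'}$. Choose vertices $y_1,y_2$ of $z_{i-1}[1,b_i]$ within $7\delta+\frac12$ of $\gamma(\rho_i)$ and $\gamma(\rho_i+R')$. Choose vertices $y'_1,y'_2$ of $z_{i'-1}[1,b_{i'}]$ in the same way for the reflected points. Then $d(y_1,y_2)\ge R$, and $d(v_{t(i)}y_s,y'_s)\le D$ for $s=1,2$.

So $\varphi_i$ carries two vertices of $[1,b_i]$, at distance at least $R$ from each other, to within $D$ of two vertices of $[1,b_{i'}]$. There are finitely many possibilities for these four vertices, because $b_i,b_{i'}\in S^\ell$. If $\varphi$ and $\varphi'$ both have this property for the same four vertices, then $\varphi^{-1}\varphi'$ moves the first two by at most $2D$. By acylindricity there are finitely many such elements.
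\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

Divide the blocks into $n/(\ell q)$ consecutive \emph{stretches} of $q$ blocks. Let $\xi_j$ be the sequence of steps in stretch $j$, and let $V_j$ be their product, with law $\nu=\mu^{*\ell q}$.

\paragraph{The record.}
Off $\Omega$ the record $\D$ is a blank symbol. On $\Omega$ it consists of:
\begin{enumerate}
\item the scheme;
\item the intervals $I_1,\ldots,I_m$, the set of anchored blocks, and $\lfloor2\rho_i\rfloor$ for each anchored block;
\item the value $b_i$ of each unanchored block;
\item for each stretch containing an anchored block, the elements $\varphi_{i_1}$, $\varphi_{i_2}$ and $b_{i_2}$, where $i_1\le i_2$ are its first and last anchored blocks.
\end{enumerate}
All endpoints and all $c_t$ are half-integers, so items (1) and (2) determine every $t(i)$ and every $i'$. Item (2) takes at most $(2\ell+1)^{2m}$ values. By Lemma \ref{lem:schemes},
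\[
H(\D)\le2g\log n+o(n)+\frac{2n}\ell\log(2\ell+1)+\ell\,\E u\cdot\log|S|+\frac n{\ell q}\big(2\log|\Phi|+\ell\log|S|\big).
\]
Let $\varepsilon>0$. Choose $\ell$ using Lemma \ref{lem:anchored}, and then $q$ using \eqref{eq:shannon}, so that for all large $n$,
\begin{equation}\label{eq:choices}
H(\D)\le2g\log n+\varepsilon n,\qquad\ell\,\E u\le\varepsilon n,\qquad\E\big|-\log\nu(V_j)-h\ell q\big|\le\varepsilon\ell q .
\end{equation}

\paragraph{Recovering the increments.}
Call a stretch \emph{clean} if it contains an anchored block and the union of its intervals $I_i$ lies in a single $J_t$. This union has positive length, so $t$ is unique. At most $u/q$ stretches have no anchored block. At most $12g$ have an endpoint of some $J_t$ in the interior of their union of intervals. So at most $u/q+12g$ stretches are not clean.

Let $E_j$ be the event that stretch $j$ is clean with $\alpha(t)<t$, and $E'_j$ the event that it is clean with $\alpha(t)>t$. These events are disjoint and determined by $\D$.

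In a clean stretch $t(i_1)=t(i_2)=t$, so $v_t$ cancels in
\begin{equation}\label{eq:recover}
z_{i_1-1}^{-1}z_{i_2-1}=\varphi_{i_1}^{-1}\big(z_{i'_1-1}^{-1}z_{i'_2-1}\big)\varphi_{i_2}.
\end{equation}
The left side is $b_{i_1}\cdots b_{i_2-1}$. All other factors $b_i$ of $V_j$ are in the record.

The points $\psi(\rho_{i_1})$ and $\psi(\rho_{i_2})$ lie in the interior of $J_{\alpha(t)}$. On $E_j$, therefore, the blocks $i'_1$ and $i'_2$ precede stretch $j$, and \eqref{eq:recover} shows that $V_j$ is a function of $\D$ and the earlier stretches. On $E'_j$ these blocks follow stretch $j$, and $V_j$ is a function of $\D$ and the later stretches.

\paragraph{Conclusion.}
Apply Lemma \ref{lem:entropy} to the events $E_j$, and again, with the order of the stretches reversed, to the events $E'_j$. Adding the two inequalities and using \eqref{eq:choices},
\begin{align*}
4g\log n+2\varepsilon n\ \ge\ 2H(\D)&\ \ge\ \sum_j\E\big[-\mathbf 1_{E_j\cup E'_j}\log\nu(V_j)\big]\\
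&\ \ge\ h\ell q\left(\frac n{\ell q}-\frac{\E u}q-12g\right)-\varepsilon n\\
&\ \ge\ hn-(h+1)\varepsilon n-o(n).
\end{align*}
As $\varepsilon$ is arbitrary and $g=\E\,\ecl(w_n)+O(n^{2/3})$, this proves Theorem \ref{thm:lower}. The proof of Theorem \ref{thm:main} is complete. \qed

\section{Further applications and consequences}\label{sec:applications}

We return to $\F_r$, and keep the notation $\omega=\log(2r-1)$. By Sharp \cite[Theorem 1]{Sharp}, for even $n$ the set $\W_n$ makes up a fraction of order $n^{-r/2}$ of the reduced words of length $n$.

\subsection{Uniformly random words}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $\mu$ be uniform on the basis elements and their inverses, and let $|\cdot|$ be word length. Then $|w_t|/t\to\lambda=(r-1)/r$ almost surely. Given its length, $w_t$ is uniform on a sphere. It follows that $h=\lambda\omega$.

The first time at which $|w_t|=n$ is almost surely asymptotic to $n/\lambda$. So with probability tending to one it lies in a deterministic window of length $o(n)$ around $n/\lambda$. Hence there are times $t=t(n)\sim n/\lambda$ with $\PP(|w_t|=n)\ge1/n$ for all large $n$.

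The event $w_t\in\W_n$ then has probability at least a constant times $n^{-1-r/2}$, and conditioned on it $w_t$ is uniform in $\W_n$. Since $ht/\log t\sim\omega n/\log n$, the result follows from Theorem \ref{thm:main} at time $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ratio}]
For (1), combine Theorem \ref{thm:free} with the theorem of Calegari and Walker and with \cite[Corollary 1.11]{MP}. For (2), combine it with \eqref{eq:MP}.
\end{proof}

\subsection{Counting words of given commutator length}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Put $g=\lfloor\theta n/\log n\rfloor$. By Fact \ref{fact:culler} and Lemma \ref{lem:sides}, a word $w\in\W_n$ with $\cl(w)\le g$ is determined by a pairing of genus at most $g$ on $k\le12g$ subwords, by the lengths of these subwords, and by $k/2$ reduced words of total length $n/2$. By Lemma \ref{lem:HZ}, the number of choices is at most
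\[
(6g)^{2g}\,e^{o(n)}\,(2r-1)^{n/2}=\exp\big((2\theta+\omega/2+o(1))n\big).
\]
The upper bound $\omega$ is trivial.

For the lower bound, fix $0<\eta<\min(1,4\theta/\omega)$ and an even $n_1\sim\eta n$. By Theorem \ref{thm:free}, there are $\exp((\eta\omega+o(1))n)$ words $u\in\W_{n_1}$ with $\cl(u)\le g-1$. Fix a basis element $x$, and consider
\[
w=u\,a\,x\,a^{-1}x^{-1},
\]
where $a$ is a reduced word of length $(n-n_1)/2-1$. This word is reduced provided that the first and last letters of $a$ each avoid two values. For each $u$, this leaves at least $(2r-1)^{|a|-2}$ choices of $a$. The resulting words are distinct, lie in $\W_n$, and have $\cl(w)\le g$. Their number is at least $\exp((\omega/2+\eta\omega/2+o(1))n)$. Now let $\eta$ increase to $\min(1,4\theta/\omega)$.
\end{proof}

\section{Open problems}\label{sec:open}

In the first three problems, $w$ is uniformly random in $\W_n$.
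\begin{enumerate}
\item How does $\cl(w^m)/m$ pass from $\cl(w)$ to $\scl(w)$? A heuristic count of surfaces suggests
\[
\frac{\cl(w^m)}m\sim\frac{n\log(2r-1)}{4\log\big(n\cdot\min(m,\sqrt n)\big)} .
\]
This would mean that nearly extremal surfaces wrap at least $n^{1/2-o(1)}$ times around $w$. Our lower bound does not extend to large $m$, because the surface then carries more information than the word.
\item What is the next term in Theorem \ref{thm:free}? The count in the proof of Theorem \ref{thm:count} suggests replacing $\log n$ by $\log n+2\log\log n+O(1)$. What is the size of the fluctuations? By \eqref{eq:conc} it is at most $n^{1/2+o(1)}$.
\item Is the order of vanishing in Corollary \ref{cor:ratio}(2) asymptotically exact? Surfaces of the required genus exist by Theorem \ref{thm:free}, but one must rule out cancellation among the $L^2$-Euler characteristics in the expansion of \cite{MP}.
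\item Does a random null-homologous closed geodesic of length about $L$ in a closed hyperbolic $d$-manifold have filling genus $\big(\frac{d-1}4+o(1)\big)L/\log L$?
\end{enumerate}

\end{document}
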